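\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}{Result}

\newcommand{\eps}{\epsilon}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hJ}{\widehat{J}}
\newcommand{\hU}{\widehat{U}}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\poly}{poly}

\title{A Regularity Lemma for Triangle-Dense Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gupta, Roughgarden, and Seshadhri showed that a graph of triangle density $\tau$ has disjoint dense clusters holding an $\Omega(\tau^4)$ fraction of its triangles. We give a structure theorem that accounts for almost all of the triangles. After each vertex is split into $O(1/\tau)$ copies, $99\%$ of the triangles lie in a quasirandom blow-up of a bounded-degree graph. This follows from a regularity and counting lemma that holds for every graph, whatever its sparsity or degree sequence. The lemma produces, in near-linear time, a block model with bounded overlap that reproduces the count of every small $2$-connected subgraph inside every vertex set. The dependence of the number of copies on $\tau$ is optimal, and our single-exponential degree bound is necessary.

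We also answer two questions of Gupta, Roughgarden, and Seshadhri. If induced four-cycles have density a small multiple of $\tau^2$, then disjoint \emph{near-cliques} hold an $\Omega(\tau^3)$ fraction of the triangles, and both exponents are optimal. Several triangle-based partitioning problems have subexponential approximation schemes on triangle-dense graphs of unbounded average degree.
\end{abstract}

\section{Introduction}\label{sec:intro}

What does a sparse graph with many triangles look like? Gupta, Roughgarden, and Seshadhri~\cite{GRS} took this question as the start of a theory of social networks that relies on no generative model. They proved that such a graph contains disjoint dense clusters holding a constant fraction of its triangles. They compared this result with the planar separator theorem and with Szemer\'edi's regularity lemma.

The regularity lemma gives more. It describes all but a negligible part of a dense graph, and the description is precise enough to count subgraphs and to solve optimization problems. The clusters of~\cite{GRS} may miss most of the triangles, and they do not determine any subgraph count. This leads to our main question.
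\begin{itemize}
\item[] \emph{Does a sparse graph with many triangles have a simple description that accounts for almost all of its triangles, and from which its other small subgraphs can be counted?}
\end{itemize}
We show that it does, provided that a vertex may play a bounded number of separate roles.

\subsubsection*{Personas and Templates}

Let $G=(V,E)$ have $n$ vertices, none of them isolated, and $m$ edges. Write $d_v$ for the degree of $v$, $t(G)$ for the number of triangles, and $w(G)$ for the number of wedges (two-edge paths). The \emph{triangle density} of $G$ is $3t(G)/w(G)$, and $G$ is \emph{$\tau$-triangle dense} if this is at least $\tau$.

An \emph{embedding} of a graph $H$ in $G$ is an injection $V(H)\to V$ that sends edges to edges. We write $\emb(H,G)$ for the number of embeddings. Our patterns $H$ are \emph{$2$-connected}: they have at least three vertices and stay connected when any one vertex is removed. For patterns on $k$ vertices, the natural unit is
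\[
s_k=\sum_{v:\ d_v\ge2} d_v^{\,k-1}.
\]
Indeed, growing an embedding from its vertex of largest degree shows that $\emb(H,G)\le k s_k$. Also $s_3\le 4w(G)$, so
\begin{equation}\label{eq:s3}
s_3\le 12\,t(G)/\tau\qquad\text{if $G$ is $\tau$-triangle dense.}
\end{equation}

\begin{definition}[Decomposition]\label{def:dec}
A \emph{$(p,\Delta)$-decomposition} of $G$ has two parts.
\begin{itemize}
\item A \emph{split graph} $\hG$. Each vertex of $G$ is replaced by at most $p$ \emph{personas}. Each edge $uv$ is either discarded or replaced by one edge between a persona of $u$ and a persona of $v$.
\item A partition of the personas into \emph{blocks}, none containing two personas of the same vertex. A block containing a persona of $v$ has at most $\Delta d_v$ members. Each block has edges to at most $\Delta$ blocks, itself included.
\end{itemize}
An embedding in $G$ \emph{survives} if it is the projection of an embedding in $\hG$. Otherwise it is \emph{lost}.
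\end{definition}

\begin{definition}[Template and Model]
For blocks $X$ and $Y$, let $\rho(X,Y)$ be the fraction of pairs in $X\times Y$ that are edges of $\hG$. The block sizes and these densities form the \emph{template}, a weighted graph of maximum degree at most $\Delta$. Its \emph{random blow-up} $\hR$ joins any two distinct personas $x\in X$ and $y\in Y$ independently with probability $\rho(X,Y)$. The \emph{model} $R$ is the simple graph on $V$ obtained from $\hR$ by merging the personas of each vertex.
\end{definition}

Thus $R$ is a stochastic block model in which each vertex belongs to at most $p$ blocks and each block interacts with at most $\Delta$ blocks.

\subsubsection*{Our Results: A Regularity Lemma and Its Consequences}

The main result makes no assumption on the graph. It is proved, in a slightly stronger form, as Theorem~\ref{thm:main}.

\begin{result}[Regularity and Counting Lemma]\label{res:main}
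Fix $K\ge3$. For every $\eps\in(0,1/2]$, every graph $G$ has a $(p,\Delta)$-decomposition with $p=O(1/\eps)$ and $\Delta=2^{\poly(1/\eps)}$ such that, for every $2$-connected $H$ on $k\le K$ vertices:
\begin{itemize}
\item at most $\eps s_k$ embeddings of $H$ are lost;
\item for every $U\subseteq V$, we have $\bigl|\emb(H,G[U])-\EX\emb(H,R[U])\bigr|\le \eps s_k$.
\end{itemize}
For fixed $K$ and $\eps$, a randomized algorithm finds such a decomposition in expected time $O(m\log n)$.
\end{result}

Adding edges to a pattern preserves $2$-connectivity. By inclusion--exclusion, the model therefore matches \emph{induced} counts as well. For triangle-dense graphs, the additive error becomes a relative one. Following~\cite{GRS}, call $G$ \emph{everywhere $\tau$-triangle dense} if all degrees are at least $2$ and every edge $uv$ lies in at least $\tau\,|(N(u)\cup N(v))\setminus\{u,v\}|$ triangles.

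\begin{result}[Structure of Triangle-Dense Graphs]\label{res:dense}
Let $\tau,\delta\in(0,1)$. Every $\tau$-triangle dense graph has a $(p,\Delta)$-decomposition, with $p=O(1/(\delta\tau))$ and $\Delta=2^{\poly(1/(\delta\tau))}$, in which a $1-\delta$ fraction of the triangles survive. If the graph is everywhere $\tau$-triangle dense, one can also keep a $1-\delta$ fraction of the edges, with $p=O(1/(\delta\tau^2))$.
\end{result}

The examples in \S\ref{sec:examples} show that $\Omega(1/\tau)$ personas are necessary to keep even half of the triangles. They also show that in Result~\ref{res:main} we need $p=\Omega(1/\eps)$ and $\max(p,\Delta)=2^{\Omega(\eps^{-1/3})}$, even if only triangles are considered and counting is not required.

Social networks have few induced four-cycles~\cite{UBK}. The second open question of~\cite{GRS} asks whether an assumption on four-vertex subgraphs leads to a stronger decomposition into disjoint clusters. We give an answer with optimal exponents.

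\begin{definition}[Square Density and Near-Cliques]
The \emph{square density} of $G$ is
\[
\sigma(G)=\frac1{w(G)}\sum_{C}\frac{1}{\max_{v\in C}d_v},
\]
where $C$ ranges over the induced four-cycles. For $\eta\in(0,1/8]$, an \emph{$\eta$-clique} is a set $Q$ of at least three vertices, each non-adjacent to at most $\eta|Q|$ of the others.
\end{definition}

In a regular graph, $\sigma(G)$ is, up to a constant factor, the fraction of three-edge paths that lie on an induced four-cycle. An $\eta$-clique has diameter at most $2$, and its edge density and triangle density are $1-O(\eta)$. In comparison, the clusters of~\cite{GRS} are guaranteed density $\Omega(\tau^4)$.

\begin{result}[Near-Clique Decomposition]\label{res:cliques}
If $G$ is $\tau$-triangle dense and $\sigma(G)\le 2^{-23}\eta^2\tau^2$, then $G$ has disjoint $\eta$-cliques that contain an $\Omega(\eta^2\tau^3)$ fraction of its triangles. They can be found in polynomial time.
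\end{result}

When $\sigma(G)$ may be as large as $24\tau^2$, no positive fraction can be guaranteed. The fraction $\tau^3$ cannot be improved even when $\sigma(G)=0$, as we show using the Ree groups.

\paragraph{Application to Graph Partitioning.}
The fourth open question of~\cite{GRS} asks which computational problems become easier on triangle-dense graphs. In \S\ref{sec:app} we use the template to choose a vertex set of prescribed size that contains the most triangles, or that cuts the most or the fewest. We achieve additive error $\delta\,t(G)$ in time $2^{O(n^2/m)}\poly(n)$. This is subexponential whenever the average degree tends to infinity.

\subsection{Discussion}

\paragraph{Generative Models Revisited.}
Several models of social networks are built from small, dense, random-like communities, with or without overlap~\cite{SKP,YL,AGSS}. They take this structure as a hypothesis. Result~\ref{res:main} derives a version of it for every graph. Whatever process produced $G$, some overlapping block model has nearly the same expected $2$-connected subgraph counts.

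\paragraph{Earlier Decompositions.}
Basu, Bera, and Seshadhri~\cite{BBS} proved a spectral version of the theorem of~\cite{GRS}. It again gives disjoint clusters that capture a polynomially small fraction of the graph. Basu and Seshadhri~\cite{BS} recently allowed overlap. Their algorithm approximately recovers every ``identifiable triadic cohort,'' which is an expanding, triangle-rich subgraph of diameter $2$ with a vertex that essentially belongs to it alone. These theorems do not guarantee that most triangles are covered, and they do not count subgraphs.

\paragraph{Earlier Regularity Lemmas.}
Chung~\cite{Chung} partitions a triangle-dense graph into boundedly many parts between which the clustering coefficient is nearly uniform. This requires a tower-type number of parts~\cite{AM}, and in a sparse graph the parts are much larger than the dense clusters. Counting lemmas for the usual sparse regularity lemma need an additional assumption, such as a pseudorandom host graph~\cite{CFZ} or few four-cycles~\cite{CFSZ}. Our normalization is a degree-sensitive form of the one Frenkel~\cite{Frenkel} uses to define convergence at intermediate densities.

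The closest work in method is the sparse decomposition of Hladk\'y, Koml\'os, Piguet, Simonovits, Stein, and Szemer\'edi~\cite{HKPSSS}. It builds on ideas of Ajtai, Koml\'os, Simonovits, and Szemer\'edi and was designed for embedding trees. We take from it the removal of edge-disjoint dense spots and the grouping of vertices by the spots that contain them. In~\cite{HKPSSS}, vertices that fall into small groups are set aside and are not regularized. When communities overlap, this can happen to every vertex. The new steps here are the splitting rule that removes this obstacle, and the counting lemma. The word ``persona'' and the idea of splitting vertices to separate communities come from the ego-splitting framework of Epasto, Lattanzi, and Paes Leme~\cite{ELP}.

\paragraph{Limits of the Results.}
As with other regularity lemmas, the constants are large. A bounded-degree graph is its own template, so the content of Result~\ref{res:main} lies in its independence of the degrees. The model need not match the counts of patterns with a cut vertex, because edges that lie on few short cycles may be discarded.

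\section{An overview of the argument}\label{sec:over}

We first remove edge-disjoint dense \emph{spots}. A spot is a dense subgraph whose size is comparable to the degrees of its vertices, so each vertex lies in boundedly many spots. Once no spot remains, the leftover edges lie on few short cycles and can be discarded.

It is tempting to group the vertices by the spots that contain them. The rook's graph shows why this fails. Its vertices are the cells of a square board, and its spots are the rows and columns. Every cell forms its own group, and each spot meets unboundedly many others. The remedy is to give every cell one persona for its row and one for its column.

In general, call two spots \emph{linked} if they share a constant fraction of their vertices. Each spot is linked to boundedly many others. The personas of $v$ are the connected components, under linking, of the spots containing $v$. A persona is then a small connected set in a graph of bounded degree. Each spot therefore meets only boundedly many kinds of personas, and this bounds the degree of the template.

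Splitting destroys few copies of a $2$-connected pattern $H$. Suppose two edges of a copy meet at a vertex and lie in unlinked spots. We can embed the rest of $H$ first, since it is connected. The remaining vertex must then lie in one of boundedly many small intersections.

Almost every copy is thus confined to a bounded collection of spots of comparable size. There the dense theory applies, and we regularize each spot separately with the Frieze--Kannan lemma.

Result~\ref{res:cliques} has a separate proof, which alternates cleaning and extraction as in~\cite{GRS}. It uses an observation familiar from~\cite{GHS,GS}: a non-edge inside the common neighborhood of a non-edge forms an induced four-cycle.

\section{Constructing the template}\label{sec:main}

We find the spots in \S\ref{sec:spots} and define the decomposition in \S\ref{sec:split}. We bound the lost embeddings in \S\ref{sec:lost} and prove the counting lemma in \S\ref{sec:count}. These pieces are combined in \S\ref{sec:together}.

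\subsection{Preliminaries}

Degrees and neighborhoods refer to $G$ unless stated otherwise. A \emph{scale} is a number $D\in\{2,4,8,\dots\}$, and $V_D=\{v: 2\le d_v\le D\}$. Given $K\ge3$ and $\eps\in(0,1/2]$, define
\begin{gather*}
\theta=\frac1{\lceil 5K^2/\eps\rceil},\qquad \beta=(\theta/2)^K,\qquad \gamma=\frac{\beta^4}{16},\qquad \Lambda=\frac{2}{\gamma^{K+1}},\\
\mu=\frac{\theta^{K+1}\gamma^2}{2K^3\Lambda^K},\qquad L=\frac{2}{\gamma\mu},\qquad \xi=\frac{\theta}{3K^2L^{K^2}\Lambda^{K+1}}.
\end{gather*}
For fixed $K$, all these numbers and their reciprocals are at most $\poly(1/\eps)$. Throughout the section, $H$ is a $2$-connected graph on $k\le K$ vertices. Constants in running times depend on $K$ and $\eps$.

The \emph{cut norm} of a matrix is $\|M\|_\square=\max_{S,T}\bigl|\sum_{x\in S,y\in T}M(x,y)\bigr|$. By bilinearity, it also bounds $\bigl|\sum_{x,y} f(x)g(y)M(x,y)\bigr|$ for all $[0,1]$-valued $f$ and $g$. We use the weak regularity lemma in the following algorithmic form.

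\begin{theorem}[\cite{FK,FLZ}]\label{thm:fk}
Let $A$ be the adjacency matrix of a graph on $N$ vertices. In time $O_\xi(N^2)$ one can partition the vertices into at most $2^{\poly(1/\xi)}$ parts such that the matrix $A'$, obtained by averaging $A$ over each pair of parts, satisfies $\|A-A'\|_\square\le\xi N^2$.
\end{theorem}

\subsection{Finding the dense spots}\label{sec:spots}

A \emph{spot} is a nonempty subgraph $B$ of $G$, together with a scale $D_B$, such that $V(B)\subseteq V_{D_B}$, $|V(B)|\le 2D_B$, and $B$ has minimum degree at least $\gamma D_B$. In particular,
\begin{equation}\label{eq:spot}
\gamma D_B\le d_v\le D_B\quad\text{for } v\in V(B),\qquad |V(B)|\ge\gamma D_B .
\end{equation}
A spot uses at least a $\gamma$ fraction of the edges at each of its vertices, and it has at least $\gamma^2D_B^2/2$ edges. So in an edge-disjoint family of spots, each vertex lies in at most $1/\gamma$ spots, and $\sum_B D_B^2\le 2m/\gamma^2$. An edge in no spot of the family is \emph{leftover}.

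\begin{lemma}\label{lem:spots}
There is an edge-disjoint family of spots with the following property. For every vertex $v$, every scale $D\ge d_v$, and every $Y\subseteq V_D$ with $|Y|\le D$, at most $\beta D^2$ pairs in $(N(v)\cap V_D)\times Y$ are leftover edges. With probability at least $1-1/n$, such a family can be found in expected time $O(m\log n)$.
\end{lemma}

\begin{proof}
Start with the empty family. An edge $xy$ is \emph{eligible} at scale $D$ if $\gamma D\le d_x,d_y\le D$. To \emph{probe} it, take the leftover graph induced on $Z=(N(x)\cup N(y))\cap V_D$, and repeatedly remove from it vertices of degree less than $\gamma D$. If anything remains, add it to the family as a spot of scale $D$. A probe takes time $O(D^2)$. Afterwards $Z$ spans at most $\gamma D|Z|\le2\gamma D^2$ leftover edges.

In one \emph{round}, for each scale $D$, we probe each eligible edge independently with probability $1/D^2$. An edge is eligible at $O(\log(1/\gamma))$ scales, so a round takes expected time $O(m)$.

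Fix $v$ and $D\ge d_v$, and put $X=N(v)\cap V_D$. Suppose that some $Y$ violates the property at the start of a round. Let $F\subseteq X\times Y$ be the set of leftover pairs, so $|F|>\beta D^2$. For $(x,y)\in F$, let $c(x,y)$ count the pairs $(x',y')\in F$ with $(x',y),(x,y')\in F$. Two applications of Cauchy--Schwarz give
\[
\sum_{(x,y)\in F}c(x,y)\ \ge\ \frac{|F|^4}{|X|^2|Y|^2}\ \ge\ \beta^4D^4=16\gamma D^4 .
\]
Both $|F|$ and $c(x,y)$ are at most $D^2$. Hence at least $8\gamma D^2$ pairs, and so at least $4\gamma D^2$ edges, have $c(x,y)\ge8\gamma D^2$. Each such edge is eligible, because $c(x,y)\le D\min(d_x,d_y)$. Its set $Z$ spans at least $4\gamma D^2$ leftover edges incident to $X$.

One of these edges is probed with probability at least $1-e^{-4\gamma}\ge2\gamma$. In that case at least $2\gamma D^2$ edges incident to $X$ cease to be leftover during the round. At most $D^2$ edges are incident to $X$, so this happens in at most $1/(2\gamma)$ rounds. Once the property holds for $v$ and $D$, it continues to hold, and it is trivial when $\beta D^2\ge n^2$. A Chernoff bound and a union bound over $v$ and $D$ show that $O(\gamma^{-2}\log n)$ rounds suffice.
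\end{proof}

From now on, ``spot'' means a member of this family.

\subsection{Splitting the vertices}\label{sec:split}

Spots $B$ and $B'$ are \emph{linked} if
\[
|V(B)\cap V(B')|\ \ge\ \mu\max(D_B,D_{B'}).
\]
Every spot is linked to itself, by \eqref{eq:spot}. Since $\sum_{B'}|V(B)\cap V(B')|\le 2D_B/\gamma$, each spot is linked to at most $L$ spots.

\textbf{The splitting procedure:} For each vertex $v$, take the graph of links among the spots containing $v$. Create one persona of $v$ for each connected component, and say that the persona \emph{holds} the spots of its component. Discard the leftover edges. Attach each edge $uv$ of a spot $B$ to the personas of $u$ and $v$ that hold $B$. Then, in a single pass over all vertices $v$, delete the personas of $v$ that received fewer than $\theta d_v$ edges. The result is $\hG$.

Each vertex keeps at most $1/\theta$ personas. Let $\hB$ consist of the remaining personas that hold $B$ and the edges between them that come from $B$. Then $|V(\hB)|\le2D_B$, and $\hG$ is the edge-disjoint union of the graphs $\hB$.

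\textbf{The grouping procedure:} If $D_B\le1/\xi$, partition $V(\hB)$ into singletons. Otherwise partition it by applying Theorem~\ref{thm:fk} to $\hB$. Put two personas in the same block if they hold the same spots and lie in the same part of each.

Both procedures run in time $O(m\log n)$, since each vertex lies in $O(1)$ spots and $\sum_BD_B^2=O(m)$.

\begin{lemma}\label{lem:degree}
This is a $(1/\theta,\Delta)$-decomposition with $\Delta=2^{\poly(1/\eps)}$.
\end{lemma}

\begin{proof}
Let $P=2^{\poly(1/\xi)}$ bound the number of parts of any $\hB$. The spots of a persona holding $B$ form a connected set of at most $1/\gamma$ spots. This set is traced by some walk of $2/\gamma$ links starting at $B$, so there are at most $L^{2/\gamma}$ possibilities for it. Hence $V(\hB)$ is a union of at most $(L^2P)^{1/\gamma}$ blocks.

Blocks joined by an edge hold a common spot. So each block has edges to at most $\Delta=\gamma^{-1}(L^2P)^{1/\gamma}$ blocks. A block containing a persona of $v$ that holds $B$ has at most $2D_B\le2d_v/\gamma\le\Delta d_v$ members. Different personas of one vertex hold different spots, so they lie in different blocks.
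\end{proof}

Let $A_B$ be the adjacency matrix of $\hB$, extended by zeros to all personas. Let $W_B$ be its average over each pair of blocks. Both matrices vanish outside $V(\hB)\times V(\hB)$. The matrix $\sum_BA_B$ is the adjacency matrix of $\hG$, and $\sum_BW_B(x,y)=\rho(X,Y)$ for $x\in X$ and $y\in Y$.

\begin{claim}\label{clm:cut}
We have $\|A_B-W_B\|_\square\le2\xi(2D_B)^2$. Moreover, for all $[0,1]$-valued $f$ and $g$,
\[
\Bigl|\sum_{x\ne y}f(x)g(y)(A_B-W_B)(x,y)\Bigr|\le3\xi(2D_B)^2 .
\]
\end{claim}

\begin{proof}
If $D_B\le1/\xi$ then $W_B=A_B$. Otherwise let $A'$ be the matrix from Theorem~\ref{thm:fk}. Averaging over pairs of blocks does not increase the cut norm. Since the blocks refine the parts, it takes $A_B-A'$ to $W_B-A'$. The triangle inequality gives the first bound. Omitting the diagonal changes the sum by at most $2D_B\le\xi(2D_B)^2$.
\end{proof}

\subsection{Bounding the lost embeddings}\label{sec:lost}

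We identify three ways in which an embedding can be lost. Each bad map will be \emph{charged} to one vertex of its image.

Let $\phi$ be an embedding of $H$ in $G$, and let $v$ be a vertex of largest degree in its image. Call $\phi$ \emph{thin} if, for some $i\in V(H)$, either $d_{\phi(i)}<\theta d_v$, or all edges of the copy at $\phi(i)$ were attached to one persona that was then deleted.

\begin{claim}\label{clm:thin}
The thin embeddings can be charged so that each $v$ receives at most $2k^2\theta d_v^{k-1}$.
\end{claim}

\begin{proof}
Charge $\phi$ to a vertex $v=\phi(a)$ of largest degree. Fix $v$, $a$, $i$, and which alternative holds. Choose a spanning tree of $H$ containing two edges at $i$, and embed it one vertex at a time, starting from $a$. Each step has at most $d_v$ choices. Of the two edges at $i$, the one embedded later leads from $i$ to a new vertex. That step has fewer than $\theta d_v$ choices under either alternative. (Under the second, the earlier edge has already determined the persona.)
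\end{proof}

\begin{claim}\label{clm:left}
The embeddings that are not thin and that use a leftover edge can be charged so that each $v$ receives at most $k^2\theta d_v^{k-1}$.
\end{claim}

\begin{proof}
Fix the edge $ij$ of $H$ that maps to a leftover edge, and choose a neighbor $a\ne i$ of $j$. Charge $\phi$ to $v=\phi(a)$. Let $D$ be the scale with $d_v/\theta\le D<2d_v/\theta$. Since $\phi$ is not thin, its image lies in $V_D$.

For $y\in V_D$, let $f(y)$ count the embeddings of $H-j$ in $G[V_D]$ that send $a$ to $v$ and $i$ to $y$. The graph $H-j$ is connected, so $\sum_yf(y)\le D^{k-2}$ and $f(y)\le D^{k-3}$. Let $g(y)$ count the leftover edges from $y$ to $N(v)\cap V_D$. The number of choices for $\phi$ is at most $\sum_yf(y)g(y)$.

Let $Y$ consist of the $\min(D,|V_D|)$ vertices with the largest values of $g$. The bounds on $f$ and Lemma~\ref{lem:spots} give
\[
\sum_yf(y)g(y)\le D^{k-3}\sum_{y\in Y}g(y)\le\beta D^{k-1}\le\theta d_v^{k-1}.\qedhere
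\]
\end{proof}

The third case also arises in the counting lemma, so we treat maps that need not be embeddings. A map from the vertices of a graph to $V$ is \emph{local} if the two ends of each edge are sent into the vertex set of a common spot.

\begin{claim}\label{clm:local}
Let $F$ be a connected graph on $j\le K$ vertices. At most $(\Lambda d_v)^{j-1}$ local maps send a given vertex of $F$ to $v$. Every spot that meets the image of such a map has scale at most $\Lambda d_v$.
\end{claim}

\begin{proof}
By \eqref{eq:spot}, degrees within a spot differ by a factor of at most $1/\gamma$. So every image vertex has degree at most $d_v/\gamma^{K-1}$, and every spot containing it has scale at most $d_v/\gamma^K$. These at most $1/\gamma$ spots together have at most $\Lambda d_v$ vertices. Now choose the images along a spanning tree of $F$.
\end{proof}

A local map $\phi:V(H)\to V$ is \emph{tangled} if one of the following holds.
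\begin{itemize}
\item[(T1)] For some $i\in V(H)$ with neighbors $j$ and $j'$, possibly equal, there are unlinked spots $B$ and $B'$ with $\phi(i),\phi(j)\in V(B)$ and $\phi(i),\phi(j')\in V(B')$.
\item[(T2)] For some $i\ne j$ we have $\phi(i)=\phi(j)$, and this vertex lies in two unlinked spots.
\end{itemize}

\begin{claim}\label{clm:tangled}
The tangled maps can be charged so that each $v$ receives at most $\theta^{K+1}d_v^{k-1}$.
\end{claim}

\begin{proof}
In both cases charge $\phi$ to $v=\phi(j)$. Since $H-i$ is connected, Claim~\ref{clm:local} leaves at most $(\Lambda d_v)^{k-2}$ choices for the restriction of $\phi$ to $H-i$.

In case (T1), this restriction fixes $\phi(j)$ and $\phi(j')$, so there are at most $\gamma^{-2}$ choices for $B$ and $B'$. These spots are unlinked and have scale at most $\Lambda d_v$. Their intersection therefore offers fewer than $\mu\Lambda d_v$ choices for $\phi(i)$.

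In case (T2), the restriction determines $\phi$. Two unlinked spots meet at $v$, so $1<\mu\Lambda d_v$.

Summing over $i$, $j$, and $j'$, the charge is at most $2k^3\gamma^{-2}\mu(\Lambda d_v)^{k-1}\le\theta^{K+1}d_v^{k-1}$.
\end{proof}

\begin{lemma}\label{lem:lost}
The lost embeddings can be charged so that each $v$ receives at most $4K^2\theta d_v^{k-1}$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ uses no leftover edge and is neither tangled nor thin. The edges of the copy at $\phi(i)$ belong to pairwise linked spots, so they were attached to one persona. That persona was not deleted. Hence $\phi$ survives. Now add the bounds of Claims~\ref{clm:thin}, \ref{clm:left}, and~\ref{clm:tangled}.
\end{proof}

\subsection{Counting from the template}\label{sec:count}

Fix a nonempty $U\subseteq V$, and let $\hU$ be the set of its personas. Let $d_U$ be the largest degree of a vertex in $U$, and put
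\[
s_k(U)=\sum_{v\in V:\ d_v\ge2}\min(d_v,d_U)^{k-1}\ \le\ s_k .
\]
We measure errors by $s_k(U)$, so that a few hubs cannot drown out the counts among vertices of smaller degree. A map $V(H)\to U$ is the projection of at most $\theta^{-k}$ maps $V(H)\to\hU$. By Claim~\ref{clm:tangled},
\begin{equation}\label{eq:tangled}
\theta^{-k}\cdot\#\{\text{tangled maps }V(H)\to U\}\ \le\ \theta s_k(U).
\end{equation}

The next lemma shows that merging personas has little effect on the counts.

\begin{lemma}\label{lem:merge}
Let $\hJ$ be a graph on the personas in which the two ends of each edge hold a common spot. Let $J$ be the simple graph obtained by merging the personas of each vertex. Then
\[
\bigl|\emb(H,\hJ[\hU])-\emb(H,J[U])\bigr|\le\theta s_k(U).
\]
\end{lemma}

\begin{proof}
Group the embeddings in $\hJ[\hU]$ by their projections. Both counts are then sums over local maps $\phi:V(H)\to U$. A tangled map contributes between $0$ and $\theta^{-k}$ to each. By \eqref{eq:tangled}, it suffices to show that every other local map $\phi$ contributes equally to both.

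Since (T1) fails, all spots that contain both $\phi(i)$ and the image of a neighbor of $i$ are pairwise linked. They are therefore held by a single persona $\psi(i)$ of $\phi(i)$, possibly a deleted one. For each edge $ij$ of $H$, the only possible edge of $\hJ$ over $\phi(i)\phi(j)$ is $\psi(i)\psi(j)$. So $\psi$ is the only candidate for an embedding over $\phi$, and it sends edges to edges exactly when $\phi$ does.

If $\phi$ is injective, so is $\psi$. The converse holds because (T2) fails and a vertex with two personas lies in two unlinked spots.
\end{proof}

\begin{lemma}\label{lem:count}
We have $\bigl|\emb(H,\hG[\hU])-\EX\emb(H,\hR[\hU])\bigr|\le2\theta s_k(U)$.
\end{lemma}

\begin{proof}
Let $\lambda$ range over all assignments of a spot to each edge of $H$, and let $\psi$ range over the injections $V(H)\to\hU$. The two quantities are
\[
\sum_\lambda\sum_\psi\prod_{ij\in E(H)}A_{\lambda(ij)}(\psi(i),\psi(j))
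\qquad\text{and}\qquad
\sum_\lambda\sum_\psi\prod_{ij\in E(H)}W_{\lambda(ij)}(\psi(i),\psi(j)).
\]
Call $\lambda$ \emph{coherent} if any two edges of $H$ that share a vertex receive linked spots.

If $\lambda$ is not coherent, then every $\psi$ with a nonzero term has a tangled projection. For fixed $\psi$, the terms of either expression sum over $\lambda$ to at most $1$. By \eqref{eq:tangled}, the incoherent assignments contribute between $0$ and $\theta s_k(U)$ to each expression.

Now fix an edge $e$ of $H$ and a spot $B$, and consider the coherent assignments with $\lambda(e)=B$. There are at most $L^{K^2}$ of them. Linked spots share a vertex, so their scales differ by a factor of at most $1/\gamma$. Hence every spot $B'$ used by $\lambda$ satisfies $2D_{B'}\le 2D_B/\gamma^K\le\Lambda D_B$.

For one such $\lambda$, replace $A$ by $W$ on the edges of $H$ one at a time. When treating the edge $ij$, first fix the images of the other $k-2$ vertices. At most $(\Lambda D_B)^{k-2}$ choices can give nonzero terms. For each of them, the change has the form
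\[
\sum_{x\ne y}f(x)g(y)\bigl(A_{\lambda(ij)}-W_{\lambda(ij)}\bigr)(x,y).
\]
Here $f$ and $g$ take values in $[0,1]$. They absorb the other factors, and the conditions that $x$ and $y$ lie in $\hU$ and avoid the fixed images. By Claim~\ref{clm:cut}, the total change for $\lambda$ is at most $3K^2\xi(\Lambda D_B)^k$.

All these terms vanish unless $B$ meets $U$. In that case \eqref{eq:spot} gives $D_B\le\min(d_v,d_U)/\gamma$ for every $v\in V(B)$. Therefore
\[
\sum_{B\text{ meeting }U}D_B^k\le\sum_B\sum_{v\in V(B)}\frac1\gamma\Bigl(\frac{\min(d_v,d_U)}{\gamma}\Bigr)^{k-1}\le\frac{s_k(U)}{\gamma^{k+1}}\le\Lambda s_k(U).
\]
So the coherent contributions differ by at most $3K^2\xi L^{K^2}\Lambda^{K+1}s_k(U)=\theta s_k(U)$.
\end{proof}

\subsection{Putting the pieces together}\label{sec:together}

The following theorem contains Result~\ref{res:main}.

\begin{theorem}\label{thm:main}
Let $K\ge3$ and $\eps\in(0,1/2]$. Every graph $G$ has a $(p,\Delta)$-decomposition with $p=\lceil5K^2/\eps\rceil$ and $\Delta=2^{(1/\eps)^{O_K(1)}}$ such that the following hold for every $2$-connected $H$ on $k\le K$ vertices.
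\begin{enumerate}
\item[(a)] Each lost embedding of $H$ can be charged to a vertex of its image so that every $v$ receives at most $\eps d_v^{k-1}$.
\item[(b)] The adjacency matrix of $\hG$ is within $\eps m$, in cut norm, of its average over pairs of blocks.
\item[(c)] For every nonempty $U\subseteq V$, both $\EX\emb(H,\hR[\hU])$ and $\EX\emb(H,R[U])$ are within $\eps s_k(U)$ of $\emb(H,G[U])$.
\end{enumerate}
With probability at least $1-1/n$, the decomposition is found in expected time $O_{K,\eps}(m\log n)$.
\end{theorem}

\begin{proof}
The parameters and the running time were established in \S\ref{sec:spots} and \S\ref{sec:split}. Part (a) follows from Lemma~\ref{lem:lost}. For (b), Claim~\ref{clm:cut} bounds the distance by $\sum_B8\xi D_B^2\le16\xi m/\gamma^2\le\eps m$.

For (c), let $G^\circ\subseteq G$ be obtained from $\hG$ by merging personas. Consider the sequence
\[
\emb(H,G[U]),\quad \emb(H,G^\circ[U]),\quad \emb(H,\hG[\hU]),\quad \EX\emb(H,\hR[\hU]),\quad \EX\emb(H,R[U]).
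\]
Every surviving embedding lies in $G^\circ$, so the first gap is at most $4K^2\theta s_k(U)$ by Lemma~\ref{lem:lost}. Lemma~\ref{lem:merge} applies to $\hG$ and to every outcome of $\hR$, so the second and fourth gaps are at most $\theta s_k(U)$. The third is at most $2\theta s_k(U)$ by Lemma~\ref{lem:count}. Finally, $(4K^2+4)\theta\le\eps$.
\end{proof}

\begin{proof}[Proof of Result~\ref{res:dense}]
Take $K=3$. A lost triangle gives six lost embeddings. By (a) and \eqref{eq:s3}, at most $\eps s_3/6\le2\eps\,t(G)/\tau$ triangles are lost. So $\eps=\delta\tau/2$ suffices.

Now let $G$ be everywhere $\tau$-triangle dense. Each edge $uv$ lies in at least $\tau(d_u-1)\ge\tau d_u/2$ triangles. It follows that $G$ is $\tau$-triangle dense, and that adjacent degrees differ by a factor of at most $1/\tau$.

Give weight $1/d_x$ to each lost embedding of a triangle that is charged to $x$. By (a), the total weight is at most $2\eps m$. A discarded edge $uv$ lies in at least $3\tau d_u$ lost embeddings, each of weight at least $\tau/d_u$. An embedding has three edges, so at most $2\eps m/\tau^2$ edges are discarded. Take $\eps=\delta\tau^2/2$.
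\end{proof}

\section{Extracting near-cliques when induced four-cycles are rare}\label{sec:cliques}

This section proves Result~\ref{res:cliques}. We first note that an $\eta$-clique $Q$ contains at least $|Q|^3/27$ triangles. If $|Q|<8$, then $Q$ is a clique and the bound holds. Otherwise it has at least $|Q|\cdot\frac34|Q|\cdot\frac12|Q|$ ordered triangles.

The procedure deletes vertices as it runs. In this section, common neighborhoods refer to the current graph, and $t_v$ is the number of current triangles containing $v$. Degrees $d_v$ still refer to $G$. Put
\[
\alpha=\tau/48,\qquad \ell_D=\eta\alpha^2D/256 .
\]

\textbf{The near-clique procedure:} Start with the least scale $D$ satisfying $\alpha D^2\ge n^2$. While $\ell_D\ge3$, run the following phase and then halve $D$.
\begin{enumerate}
\item Apply these two rules until neither applies.
\begin{itemize}
\item \emph{Clean.} Delete a vertex $v$ with $t_v<\alpha d_v^2$.
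\item \emph{Extract.} Suppose that the common neighborhood $X$ of two vertices has $|X|\ge2\ell_D$ and contains at most $\eta|X|^2/8$ non-adjacent pairs. Let $Q$ consist of the vertices of $X$ that are non-adjacent to at most $\eta|X|/2$ others in $X$. Output $Q$ and delete it.
\end{itemize}
\item \emph{Prune.} Simultaneously delete all vertices with $t_v>\alpha D^2/4$.
\end{enumerate}
Once $\ell_D<3$, repeatedly output and delete a triangle until none remains.

The procedure runs in polynomial time. By Markov's inequality, an extracted set has $|Q|\ge|X|/2\ge\ell_D$, so it is an $\eta$-clique. Pruning maintains the invariant that $t_v\le\alpha D^2$ for the current value of $D$.

\begin{claim}\label{clm:prune}
Let $c_D$ be the number of induced four-cycles of $G$ whose vertices all have degree at most $D$. Pruning at scale $D$ destroys at most $4096\,c_D/(\eta^2\alpha D)$ triangles.
\end{claim}

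\begin{proof}
Consider the graph just before pruning, and let $U$ be the set to be pruned. Every current vertex has $\alpha d_v^2\le t_v\le\alpha D^2$, so $d_v\le D$. Write $t_{vb}$ for the number of common neighbors of $v$ and $b$.

Fix $v\in U$. The numbers $t_{vb}$, over the neighbors $b$ of $v$, sum to $2t_v>\alpha D^2/2$. The terms below $\alpha D/4$ contribute at most $\alpha D^2/4$. The squares of the remaining terms therefore sum to at least $\alpha^2D^3/16$.

For these $b$ we have $t_{vb}\ge\alpha D/4\ge2\ell_D$. No extraction is possible, so the common neighborhood of $v$ and $b$ has more than $\eta t_{vb}^2/8$ non-adjacent pairs $\{x,y\}$. This gives at least $\eta\alpha^2D^3/128=2\ell_DD^2$ triples $(v,b,\{x,y\})$.

The neighborhood of $v$ contains at most $D^2/2$ pairs. The pairs with fewer than $2\ell_D$ common neighbors thus appear in at most $\ell_DD^2$ of these triples. Summing over $v\in U$, we find at least $|U|\ell_DD^2$ triples in which $x$ and $y$ have at least $2\ell_D$ common neighbors.

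A non-adjacent pair with $M\ge2\ell_D$ common neighbors appears in at most $M^2$ triples. Since no extraction is possible, it is a diagonal of more than $\eta M^2/8$ induced four-cycles. Each such cycle has two diagonals, so
\[
c_D\ \ge\ \frac{\eta}{16}\,|U|\,\ell_DD^2=\frac{|U|\,\eta^2\alpha^2D^3}{4096}.
\]
The claim follows because pruning destroys at most $|U|\alpha D^2$ triangles.
\end{proof}

\begin{proof}[Proof of Result~\ref{res:cliques}]
Cleaning destroys at most $\alpha s_3\le t(G)/4$ triangles, by \eqref{eq:s3}. Summing a geometric series for each induced four-cycle gives $\sum_Dc_D/D\le2\sigma(G)w(G)$. By Claim~\ref{clm:prune} and $w(G)\le3t(G)/\tau$, the number of triangles destroyed by pruning is at most
\[
\frac{8192\,\sigma(G)\,w(G)}{\eta^2\alpha}\le\frac{8192\cdot144\,\sigma(G)}{\eta^2\tau^2}\,t(G)\le\frac{t(G)}4 .
\]
So at least half of the triangles are destroyed by deleting output sets.

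A set $Q$ extracted at scale $D$ contains at least $|Q|\ell_D^2/27$ triangles, and its deletion destroys at most $|Q|\alpha D^2$. Both bounds also hold for a triangle output at the end, since then $|Q|=3$ and $\ell_D<3$. Their ratio is $\ell_D^2/(27\alpha D^2)=\Omega(\eta^2\tau^3)$.
\end{proof}

\section{A gallery of extremal examples}\label{sec:examples}

The first two examples concern Results~\ref{res:main} and~\ref{res:dense}. Both use the following consequence of Definition~\ref{def:dec}. In a $(p,\Delta)$-decomposition of a $d$-regular graph, two-step walks from a given persona reach at most $\Delta^3d$ personas. The last two examples concern Result~\ref{res:cliques}.

\begin{itemize}
\item \textbf{Why $1/\tau$ personas?}
Fix $r$, $p$, and $\Delta$, and let $b\to\infty$. Take the vertex set $\{1,\dots,b\}^r$, and join two vertices if they differ in exactly one coordinate. The degree is $d=r(b-1)$, and the triangle density $\tau$ tends to $1/r$.

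Call a wedge \emph{bent} if its two edges change different coordinates. The ends of a bent wedge have two common neighbors. So a $(p,\Delta)$-decomposition keeps at most $np\Delta^3d=O(nb)$ bent wedges.

Suppose that a persona has $a_1\ge\dots\ge a_r$ edges in the $r$ directions. It is the center of at least $a_1(a_2+\dots+a_r)$ bent wedges. It lies in at most
\[
\tfrac12\sum_ia_i^2\le\tfrac12b^2+\tfrac12a_1(a_2+\dots+a_r)
\]
triangles. Hence $3t(\hG)\le npb^2/2+O(nb)$, whereas $3t(G)=nr\binom{b-1}2$. At most a $p/r+o(1)$ fraction of the triangles survive.

Keeping half of them therefore needs $p\ge r/2=\Omega(1/\tau)$. Since $t(G)=\Theta(s_3/r)$, this also gives $p=\Omega(1/\eps)$ in Result~\ref{res:main}, for any $\Delta$ that depends only on $\eps$. Without splitting, at most a $\tau+o(1)$ fraction of the triangles can be kept.

\item \textbf{Why exponential degree?}
Let $\ell+1=\lfloor(12\eps)^{-1/3}\rfloor$, and let $h\ge\ell$ be large. For $0\le j\le\ell$, let $I_j$ be the subspace of $\mathbb F_2^{h+\ell}$ supported on the coordinates $j+1,\dots,j+h$. Join two distinct vectors if their sum lies in some $I_j$. Then $n=2^{h+\ell}$ and $d\le(\ell+1)2^h$. Consider a $(p,\Delta)$-decomposition that loses at most $\eps s_3=\eps nd^2$ embeddings of a triangle.

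Choose, independently and uniformly, a vertex $v$ and vectors $x_0\in I_0$, $x_{\ell+1}\in I_\ell$, and $x_j\in I_{j-1}\cap I_j$ for $1\le j\le\ell$. For $0\le j\le\ell$, the triple $(v,v+x_j,v+x_{j+1})$ is a triangle, except with probability $O(2^{-h})$. It takes any given value with probability at most $1/(n4^{h-1})$. So it is a lost triangle with probability at most $4\eps(\ell+1)^2$.

Since $4\eps(\ell+1)^3\le1/3$, with probability at least $1/2$ all $\ell+1$ triples are surviving triangles. Consecutive ones share an edge at $v$, so they all use the same persona of $v$. Then $v+x_0$ and $v+x_{\ell+1}$ have personas joined by a two-step walk. These two vertices are independent and uniform, because $I_0+I_\ell$ is the whole space. Therefore $n^2/2\le np\Delta^3d$, and
\[
p\Delta^3\ \ge\ \frac{2^{\ell-1}}{\ell+1}=2^{\Omega(\eps^{-1/3})}.
\]

\item \textbf{Why square density $\tau^2$?}
Let $b\ge r$, and take the Cartesian product of $r$ complete tripartite graphs with parts of size $b$. The degree is $2br$ and each edge lies in $b$ triangles, so $\tau\ge1/(2r)$. A four-cycle either changes only one coordinate or is a rectangle in two coordinates. Each vertex thus lies on at most $r(2b)^3+(2br)^2$ four-cycles. Since $w(G)\ge nb^2r^2$, we get $\sigma(G)\le6/r^2\le24\tau^2$.

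The graph has no four-clique, while greedy selection finds a four-clique in any $\eta$-clique with at least four vertices. So its only $\eta$-cliques are triangles. Disjoint ones hold at most a $1/(rb^2)$ fraction of all triangles, which tends to $0$ as $b\to\infty$.

\item \textbf{Why only a $\tau^3$ fraction?}
Let $q=3^{2j+1}\ge27$. We use the following facts about the Ree group ${}^2G_2(q)$~\cite{Ward}. Its Sylow $2$-subgroups are elementary abelian of order $8$. The centralizer of an involution $x$ is $\langle x\rangle\times\mathrm{PSL}_2(q)$. A non-identity element of order prime to $6$ has an abelian centralizer.

We also use standard facts about $\mathrm{PSL}_2(q)$ for these $q$. It has $q(q-1)/2$ involutions, each with a dihedral centralizer of order $q+1$. None of its elements of order divisible by $3$ is conjugate to its inverse.

Let the vertices of $G$ be the involutions of ${}^2G_2(q)$, and join two of them if they commute. The degree is $q(q-1)$ and each edge lies in $q+2$ triangles. So $\tau=\Theta(1/q)$ and $t(G)=\Theta(nq^3)$. A clique generates a $2$-group, so it has at most seven vertices.

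Suppose that $x,y,x',y'$ is an induced four-cycle, and put $g=(yy')^2\ne1$. Then $g$ lies in the $\mathrm{PSL}_2(q)$ factor of the centralizer of $x$. Its order is odd, because the group has no element of order $4$. It is inverted by $y$, so it is conjugate to its inverse in that factor, and its order is prime to $3$. Hence the centralizer of $g$ is abelian. But it contains $x$ and $x'$, which do not commute. This contradiction shows that $\sigma(G)=0$.

Gy\'arf\'as, Hubenko, and Solymosi~\cite{GHS} proved that a graph of constant edge density with no induced four-cycle has a clique on a constant fraction of its vertices. Vertex sets of constant edge density in $G$ therefore have bounded size. Disjoint sets of this kind contain $O(n)$ triangles, which is an $O(\tau^3)$ fraction of the total.
\end{itemize}

\section{Partitioning a triangle-dense graph}\label{sec:app}

For $U\subseteq V$, let $t(U)$ be the number of triangles inside $U$. The number of triangles \emph{cut} by $U$ is $t(G)-t(U)-t(V\setminus U)$. These objectives arise in dense subgraph discovery~\cite{KS} and in motif-based clustering~\cite{BGL}. Approximation schemes for cubic objectives are known for dense instances~\cite{AKK,FK}, and in subexponential time for instances with $n^{2+\Omega(1)}$ terms~\cite{FLP}. The next theorem applies to triangle-dense graphs with far fewer triangles. Its proof follows the guess-and-round method of~\cite{AKK,FK}.

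\begin{theorem}\label{thm:app}
Fix $\tau,\delta>0$. Given a $\tau$-triangle dense graph and an integer $r$, consider maximizing $t(U)$, or maximizing or minimizing the number of triangles cut by $U$, over sets $U$ of size $r$. With high probability, each of these problems can be solved to within $\delta\,t(G)$ in expected time $2^{O(n^2/m)}\poly(n)$.
\end{theorem}

\begin{proof}
Put $d=m/n$. If $d$ is below a suitable constant, we try every set. So assume that $d$ is large. Then $s_3\ge4m^2/n-n\ge dm$. Apply Theorem~\ref{thm:main} with $K=3$ and $\eps=\min(\delta,1)\,\tau/96$. Let $z_X(U)=|X\cap\hU|$, and define
\[
\Phi(z)=\frac16\sum_{X,Y,Z}\rho(X,Y)\rho(Y,Z)\rho(X,Z)\,z_Xz_Yz_Z .
\]
The quantity $6\Phi(z(U))$ exceeds the expected number of ordered triangles in $\hR[\hU]$ only by terms with a repeated persona. These total at most $3\sum_{X,Y}\rho(X,Y)|X||Y|\le6m$. By part (c),
\begin{equation}\label{eq:phi}
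|t(U)-\Phi(z(U))|\le\eps s_3/6+m\le\eps s_3\qquad\text{for all }U.
\end{equation}

Let $a_X=\sum_Y\rho(X,Y)|Y|$ be the average degree in $\hG$ of the members of $X$. When $0\le z_Y\le|Y|$ for all $Y$, we have $0\le\partial\Phi/\partial z_X\le a_X^2/2$. Only vertices of degree at least $2$ have personas, so convexity gives $\sum_X|X|a_X^2\le s_3$. By Cauchy--Schwarz and Definition~\ref{def:dec},
\[
\sum_Xa_X^2\le\Delta^2\sum_Y|Y|^2\le2p\Delta^3m .
\]
Call a block \emph{large} if $|X|\ge\eps d/(2p\Delta^3)$. There are at most $pn$ personas, so there are $O(n/d)=O(n^2/m)$ large blocks. The other blocks satisfy $\sum|X|a_X^2\le\eps dm\le\eps s_3$.

Suppose that $|z_X(U)-z_X(U')|\le2\eps|X|$ for every large block $X$. The derivative bound gives $|\Phi(z(U))-\Phi(z(U'))|\le2\eps s_3$. By \eqref{eq:phi}, $|t(U)-t(U')|\le4\eps s_3$, and the same holds for the complements. So the objective values of $U$ and $U'$ differ by at most $8\eps s_3\le\delta\,t(G)$.

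For each large block $X$, cover $[0,|X|]$ by $\lceil1/\eps\rceil$ intervals of length $\eps|X|$. Try all $2^{O(n^2/m)}$ ways of choosing one interval per block. For each choice, use linear programming to seek $y\in[0,1]^V$ with $\sum_vy_v=r$ whose sum over each large block lies in the chosen interval. Here we regard blocks as subsets of $V$.

We round $y$ by the theorem of Beck and Fiala~\cite{BF}. It states that if each element lies in at most $j$ sets, then any vector with entries in $[0,1]$ can be rounded to a $0/1$ vector in polynomial time, changing each set sum by at most $j$. Apply it to the large blocks and $V$, with $j=p+1$. Then add or remove at most $p+1$ vertices to obtain a set $U'$ of size exactly $r$. Each large block sum has moved by at most $2p+2\le\eps|X|$, since $d$ is large.

One choice of intervals fits an optimal set $U$. For that choice, $|z_X(U)-z_X(U')|\le2\eps|X|$ for every large block. We output the best set found.
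\end{proof}

\section{Conclusions}

Once its vertices are split into a few personas, a triangle-dense graph is a quasirandom blow-up of a bounded-degree graph, apart from edges that carry a small fraction of its triangles. The template can be computed in near-linear time, and it determines the counts of all small $2$-connected subgraphs up to a small additive error. When induced four-cycles are rare, disjoint near-cliques already hold a constant fraction of the triangles.

Several questions remain.
\begin{enumerate}
\item For triangles, the best possible $\log\Delta$ lies between $\Omega(\eps^{-1/3})$ and $\poly(1/\eps)$. What is the correct exponent?
\item Is there a natural condition, satisfied by social networks, under which $\Delta$ is polynomial in $1/\eps$?
\item Can the discarded edges be replaced by a random background with few parameters, so that the model matches all connected patterns with single-exponential bounds?
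\item The uniqueness question of~\cite{GRS} has an analogue here. When is the division of a vertex's edges among its personas essentially determined by the graph?
\end{enumerate}

\begin{thebibliography}{HKP+17}
\small

\bibitem[AGSS12]{AGSS} S.~Arora, R.~Ge, S.~Sachdeva, and G.~Schoenebeck. Finding overlapping communities in social networks: Toward a rigorous approach. In \emph{Proceedings of EC}, 2012.

\bibitem[AKK99]{AKK} S.~Arora, D.~Karger, and M.~Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. \emph{Journal of Computer and System Sciences}, 58, 1999.

\bibitem[AM21]{AM} N.~Alon and G.~Moshkovitz. Limitations on regularity lemmas for clustering graphs. \emph{Advances in Applied Mathematics}, 124, 2021.

\bibitem[BBS22]{BBS} S.~Basu, S.~K. Bera, and C.~Seshadhri. Spectral triadic decompositions of real-world networks. arXiv:2211.06352, 2022.

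\bibitem[BF81]{BF} J.~Beck and T.~Fiala. ``Integer-making'' theorems. \emph{Discrete Applied Mathematics}, 3, 1981.

\bibitem[BGL16]{BGL} A.~R. Benson, D.~F. Gleich, and J.~Leskovec. Higher-order organization of complex networks. \emph{Science}, 353, 2016.

\bibitem[BS26]{BS} S.~Basu and C.~Seshadhri. Finding many overlapping dense subgraphs using triadic cohorts. arXiv:2609.04890, 2026.

\bibitem[CFSZ21]{CFSZ} D.~Conlon, J.~Fox, B.~Sudakov, and Y.~Zhao. The regularity method for graphs with few 4-cycles. \emph{Journal of the London Mathematical Society}, 104, 2021.

\bibitem[CFZ14]{CFZ} D.~Conlon, J.~Fox, and Y.~Zhao. Extremal results in sparse pseudorandom graphs. \emph{Advances in Mathematics}, 256, 2014.

\bibitem[Chu21]{Chung} F.~Chung. Regularity lemmas for clustering graphs. \emph{Advances in Applied Mathematics}, 126, 2021.

\bibitem[ELP17]{ELP} A.~Epasto, S.~Lattanzi, and R.~Paes Leme. Ego-splitting framework: From non-overlapping to overlapping clusters. In \emph{Proceedings of KDD}, 2017.

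\bibitem[FK99]{FK} A.~Frieze and R.~Kannan. Quick approximation to matrices and applications. \emph{Combinatorica}, 19, 1999.

\bibitem[FLP16]{FLP} D.~Fotakis, M.~Lampis, and V.~Th. Paschos. Sub-exponential approximation schemes for CSPs: From dense to almost sparse. In \emph{Proceedings of STACS}, 2016.

\bibitem[FLZ19]{FLZ} J.~Fox, L.~M. Lov\'asz, and Y.~Zhao. A fast new algorithm for weak graph regularity. \emph{Combinatorics, Probability and Computing}, 28, 2019.

\bibitem[Fre18]{Frenkel} P.~E. Frenkel. Convergence of graphs with intermediate density. \emph{Transactions of the American Mathematical Society}, 370, 2018.

\bibitem[GHS02]{GHS} A.~Gy\'arf\'as, A.~Hubenko, and J.~Solymosi. Large cliques in $C_4$-free graphs. \emph{Combinatorica}, 22, 2002.

\bibitem[GRS16]{GRS} R.~Gupta, T.~Roughgarden, and C.~Seshadhri. Decompositions of triangle-dense graphs. \emph{SIAM Journal on Computing}, 45, 2016. arXiv:1309.7440.

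\bibitem[GS19]{GS} L.~Gishboliner and A.~Shapira. Efficient removal without efficient regularity. \emph{Combinatorica}, 39, 2019.

\bibitem[HKP+17]{HKPSSS} J.~Hladk\'y, J.~Koml\'os, D.~Piguet, M.~Simonovits, M.~Stein, and E.~Szemer\'edi. The approximate Loebl--Koml\'os--S\'os conjecture I: The sparse decomposition. \emph{SIAM Journal on Discrete Mathematics}, 31, 2017.

\bibitem[KS22]{KS} A.~Konar and N.~D. Sidiropoulos. The triangle-densest-$k$-subgraph problem: Hardness, Lov\'asz extension, and application to document summarization. In \emph{Proceedings of AAAI}, 2022.

\bibitem[SKP12]{SKP} C.~Seshadhri, T.~G. Kolda, and A.~Pinar. Community structure and scale-free collections of Erd\H{o}s--R\'enyi graphs. \emph{Physical Review E}, 85, 2012.

\bibitem[UBK13]{UBK} J.~Ugander, L.~Backstrom, and J.~Kleinberg. Subgraph frequencies: Mapping the empirical and extremal geography of large graph collections. In \emph{Proceedings of WWW}, 2013.

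\bibitem[War66]{Ward} H.~N. Ward. On Ree's series of simple groups. \emph{Transactions of the American Mathematical Society}, 121, 1966.

\bibitem[YL12]{YL} J.~Yang and J.~Leskovec. Community-affiliation graph model for overlapping network community detection. In \emph{Proceedings of ICDM}, 2012.

\end{thebibliography}

\end{document}
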